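\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lP}{\mathbb{P}}
\newcommand{\lL}{\mathbb{L}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}
\title{Piecewise isomorphisms and K-equivalences of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that K-equivalent compact complex manifolds of dimension at most four are piecewise isomorphic. In particular, birational Calabi--Yau fourfolds have the same class in the Grothendieck ring of varieties, with no localization or completion. The bound is sharp for K\"ahler manifolds: in every dimension at least five we construct bimeromorphic compact K\"ahler manifolds with trivial canonical bundle that are not piecewise isomorphic. These examples are not projective.
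\end{abstract}

\maketitle

\section*{Introduction}
Let $f:X\dashrightarrow X'$ be a birational map of smooth projective varieties or, more generally, a bimeromorphic map of compact complex manifolds. It identifies dense open subsets of $X$ and $X'$ and leaves out a closed subset on each side. Can these two remainders be cut into pieces and matched as well? Counting Betti numbers after a single blowup shows that some hypothesis is needed. The natural one is that $f$ be a \emph{K-equivalence}, i.e., that the relative canonical divisors over $X$ and $X'$ agree on a common resolution. This is automatic when both canonical bundles are trivial.

Batyrev \cite{Bat99} showed that birational Calabi--Yau varieties have equal Betti numbers. By a theorem of Kontsevich (see \cite{DL99}), K-equivalent varieties have the same class in a completion of $K_0(\Var_\C)[\lL^{-1}]$, where $\lL$ is the class of the affine line. In low dimensions there is a direct explanation. A K-equivalence of surfaces is an isomorphism. A K-equivalence of projective threefolds is a composition of flops \cite{Kol89,Kaw02}, and a flop trades rational curves for rational curves. One would like to know if such an explanation always exists; see Ivorra and Sebag \cite{IS12} for the algebraic setting.

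\begin{ques}\label{ques:main}
Are K-equivalent manifolds piecewise isomorphic? If they are projective, do they at least have the same class in $K_0(\Var_\C)$?
\end{ques}

Neither statement is a formal consequence of Kontsevich's theorem. The class $\lL$ is a zero divisor \cite{Bor18}, the Grothendieck ring has additive torsion \cite{Tor26}, and there are birational self-maps of $\lP^4$ that do not extend to piecewise automorphisms \cite{LS24}.

We determine the dimensions in which the first part of Question~\ref{ques:main} has a positive answer for compact K\"ahler manifolds. The answer is yes in dimension at most four (Theorem~\ref{thm:four}). This settles both parts for projective fourfolds, which to our knowledge was the first open case. The answer is no in every dimension at least five, even if the canonical bundles are trivial (Theorem~\ref{thm:example}).

For \emph{projective} manifolds of dimension at least five we do not settle the question, and we have only two partial results. A K-equivalence over a base extends to a piecewise isomorphism if the fibers of its exceptional locus have dimension at most one, apart from finitely many of dimension two (Theorem~\ref{thm:fibers}). Over a $p$-adic field, K-equivalent varieties have isomorphic manifolds of rational points (Theorem~\ref{thm:padic}).

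The positive results use no classification of flops. They rest on two facts: the largest components of the exceptional loci are stably birational in pairs, and the difference of their classes is annihilated by a product of projective spaces. The second fact comes from the familiar proof of the change of variables formula by weak factorization, as in \cite{Alu05}. We then reduce modulo $\lL$, following Larsen--Lunts \cite{LL03} and Liu--Sebag \cite{LiS10}.

Section~\ref{sect:setup} establishes these two facts, and Section~\ref{sect:four} turns them into piecewise isomorphisms. The K\"ahler examples occupy Section~\ref{sect:example}. Section~\ref{sect:padic} treats $p$-adic fields.

\section{Exceptional loci of K-equivalences}\label{sect:setup}
\subsection{Conventions}
All complex spaces and varieties are reduced but may be reducible. A subset of a compact complex space is \emph{constructible} if it is a finite Boolean combination of closed analytic subsets. A \emph{piecewise isomorphism} is a bijection between constructible sets whose graph is constructible. For projective varieties, Chow's theorem and generic smoothness show that this is the usual notion: there are finite partitions into locally closed subvarieties which the bijection matches isomorphically. Over other fields we take the latter as the definition.

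A compact complex space is \emph{Moishezon} if each irreducible component is bimeromorphic to a projective variety. This property passes to closed subspaces, to images, and to spaces that are projective or generically finite over the given one \cite{Uen75}. By induction on dimension, a constructible subset $V$ of a Moishezon space is piecewise isomorphic to an algebraic variety, so it has a class $[V]\in K_0(\Var_\C)$. A holomorphic vector bundle on a Moishezon space is piecewise trivial, as one sees by applying GAGA on projective models. For $a\geq1$ we write
\[
	\langle a\rangle=[\lP^{a-1}]=1+\lL+\cdots+\lL^{a-1}.
\]

Let $f:X\dashrightarrow X'$ be a bimeromorphic map of connected compact complex manifolds. Choose a manifold $W$ with modifications $g:W\to X$ and $g':W\to X'$ such that $g'=f\circ g$. We call $f$ a \emph{K-equivalence} if the Jacobian divisors $K_{W/X}$ and $K_{W/X'}$ are equal. This does not depend on $W$, and we assume it from now on. Each prime divisor $E$ on such a $W$ then has a \emph{log discrepancy}
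\[
	a(E)=1+\operatorname{ord}_EK_{W/X}=1+\operatorname{ord}_EK_{W/X'}.
\]
Let $U\subset X$ be the Zariski open set on which $f$ is a local isomorphism, and let $U'\subset X'$ be the corresponding set for $f^{-1}$. Then $f$ restricts to an isomorphism $U\simeq U'$. The \emph{exceptional loci} are $Z=X\setminus U$ and $Z'=X'\setminus U'$. They satisfy
\begin{equation}\label{eq:preimage}
	g^{-1}(Z)=g'^{-1}(Z').
\end{equation}

\subsection{Matching the largest components}
For an irreducible closed subset $C\subsetneq X$, let $E_C$ denote the divisor obtained by blowing up the smooth locus of $C$. We use the same symbol for its strict transform on any modification where it appears.

\begin{lemma}\label{lem:disc}
Let $E\subset W$ be a prime divisor and let $c$ be the codimension of $C=g(E)$. Then $a(E)\geq c$, with equality if and only if $E=E_C$.
\end{lemma}
\begin{proof}
Near a general point of $E$, the ideal of $C$ pulls back to $\mathcal{O}(-mE)$ for some $m\geq1$. There $g$ factors through a map $h$ to the blowup of the smooth locus of $C$, and
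\[
	a(E)=1+(c-1)m+\operatorname{ord}_E\operatorname{Jac}(h)\geq c.
\]
If equality holds, then $h$ is a local isomorphism at a general point of $E$, so $E=E_C$. The converse is clear.
\end{proof}

\begin{lemma}\label{lem:rational}
The locus $Z$ has codimension at least two, and each of its points lies on a rational curve contained in $Z$. If $\dim Z\leq2$, then $Z$ is Moishezon.
\end{lemma}
\begin{proof}
The strict transform of a prime divisor of $X$ has log discrepancy one. So $g$ and $g'$ are both local isomorphisms at its general point, and the divisor meets $U$.

Let $\Gamma\subset X\times X'$ be the graph of $f$. It is dominated by an iterated blowup of $X'$ along smooth centers. Hence any two points in a fiber of $\Gamma\to X'$ are joined by a chain of rational curves in that fiber. Given $z\in Z$, choose $(z,z')\in\Gamma$. The fiber over $z'$ lies in $Z\times\{z'\}$ by (\ref{eq:preimage}). If it were a point, $f^{-1}$ would be holomorphic near $z'$. Its Jacobian divisor pulls back to $K_{W/X}-K_{W/X'}=0$, so it would be a local isomorphism, contradicting $z\notin U$. Thus the fiber contains a rational curve through $(z,z')$.

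Compact curves are projective. A compact surface of algebraic dimension zero contains finitely many curves. On a smooth compact surface of algebraic dimension one, every curve lies in a fiber of an elliptic fibration \cite{BHPV}. Neither kind is covered by rational curves, which gives the last assertion.
\end{proof}

Suppose now that $\pi:X\to B$ and $\pi':X'\to B$ are holomorphic maps to a projective variety with $\pi'\circ f=\pi$. We allow $B$ to be a point.

\begin{prop}\label{prop:match}
Let $B_0\subset B$ be an irreducible closed subset. Let $\mathcal{S}$ consist of the subsets of largest dimension among the irreducible closed subsets of $Z$ with image $B_0$, and define $\mathcal{S}'$ likewise. There is a bijection $C\mapsto C'$ from $\mathcal{S}$ to $\mathcal{S}'$ such that $C$ and $C'$ have the same codimension $c$. If both are Moishezon, then $C\times\lP^{c-1}$ and $C'\times\lP^{c-1}$ are bimeromorphic over $B_0$.
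\end{prop}
\begin{proof}
The members of $\mathcal{S}$ are components of $Z\cap\pi^{-1}(B_0)$. So $\mathcal{S}$ is finite, and so is $\mathcal{S}'$. We may therefore assume that the divisors attached to all their members appear on $W$.

Let $C\in\mathcal{S}$ have codimension $c$, and put $C'=g'(E_C)$. By (\ref{eq:preimage}) it lies in $Z'$, and its image is $B_0$. Since $a(E_C)=c$, Lemma~\ref{lem:disc} applied to $X'$ gives $\operatorname{codim}C'\leq c$. Thus $\mathcal{S}'$ is nonempty and its members have codimension at most $c$. By symmetry this codimension equals $c$. Hence $C'\in\mathcal{S}'$, and the case of equality in Lemma~\ref{lem:disc} gives $E_C=E_{C'}$. It follows that the same construction for $f^{-1}$ is inverse to $C\mapsto C'$.

The divisor $E_C=E_{C'}$ is generically the projectivized normal bundle of $C$, and also that of $C'$. Over a Moishezon base it is bimeromorphic to a product.
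\end{proof}

\subsection{A relation in the Grothendieck ring}
\begin{prop}\label{prop:torsion}
Assume that $Z$ and $Z'$ are Moishezon. There is a finite product $P$ of classes $\langle a\rangle$ such that
\[
	P\cdot([Z]-[Z'])=0\quad\mbox{in }K_0(\Var_\C).
\]
For a K-equivalence of smooth projective varieties over any field of characteristic zero, with $\pi$ and $\pi'$ as above, such a relation holds in the Grothendieck group $K_0(\Var_B)$ of varieties over $B$.
\end{prop}
\begin{proof}
We invert all the classes $\langle a\rangle$ and show that $[Z]=[Z']$.

Consider pairs $(Y,D)$ of the following kind. The manifold $Y$ is a projective modification of $X$ or of $X'$ that is an isomorphism over $U\simeq U'$. The divisor $D=\sum_jD_j$ has simple normal crossings, lies in $Y\setminus U$, and contains every exceptional divisor. Note that $Y\setminus U$ is Moishezon. Write $a_j=a(D_j)$, and let $D_J^\circ$ be the set of points of $Y\setminus U$ lying on $D_j$ exactly when $j\in J$. Define
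\[
	I(Y,D)=\sum_J\,[D_J^\circ]\prod_{j\in J}\langle a_j\rangle^{-1}.
\]
Then $I(X,\emptyset)=[Z]$ and $I(X',\emptyset)=[Z']$.

Let $C\subset Y\setminus U$ be a smooth connected center of codimension $c$ having normal crossings with $D$. Blow it up and add the exceptional divisor to the strict transform of $D$. We claim that $I$ does not change. Say $D_1,\ldots,D_m$ are the components containing $C$. The new divisor has log discrepancy
\[
	a_0=a_1+\cdots+a_m+(c-m).
\]
Over a point of $C$ the fiber is $\lP^{c-1}$. The strict transforms of $D_1,\ldots,D_m$ cut independent hyperplanes on it, and the strict transform of any other component through the point contains it. After stratifying $C$, we may trivialize the bundle so that these are the first $m$ coordinate hyperplanes. Put $b_j=a_j$ for $j\leq m$ and $b_j=1$ for $m<j\leq c$. Sort the points of $\lP^{c-1}$ by the set $M$ of their nonzero coordinates. As $\langle1\rangle=1$, the claim reduces to
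\[
	\langle a_0\rangle^{-1}\sum_{\emptyset\neq M\subset\{1,\ldots,c\}}(\lL-1)^{|M|-1}\prod_{j\notin M}\langle b_j\rangle^{-1}
	=\prod_{j=1}^c\langle b_j\rangle^{-1}.
\]
This follows from the identity in $\Z[\lL]$
\[
	\sum_{M\neq\emptyset}(\lL-1)^{|M|-1}\prod_{j\in M}\langle b_j\rangle
	=\frac{\prod_j\left(1+(\lL^{b_j}-1)\right)-1}{\lL-1}=\langle a_0\rangle.
\]

By principalization, blowups of this kind lead from $(X,\emptyset)$ and $(X',\emptyset)$ to pairs $(Y,D)$ and $(Y',D')$ whose divisors are the full complements of $U$. We apply weak factorization \cite[Thms.~0.1.1 and 0.3.1]{AKMW}, which holds for compact complex manifolds and over any field of characteristic zero. It connects $Y$ to $Y'$ by blowups and blowdowns along smooth centers disjoint from $U$. Each intermediate manifold is projective over $Y$ or over $Y'$, its boundary is a simple normal crossing divisor, and the centers have normal crossings with the boundaries. Hence $I(X,\emptyset)=I(X',\emptyset)$.

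In the algebraic case all these varieties map compatibly to $B$, and the same computation takes place in $K_0(\Var_B)$.
\end{proof}

\section{Construction of piecewise isomorphisms}\label{sect:four}
We keep the notation of Section~\ref{sect:setup} and prove the following.

\begin{thm}\label{thm:four}
Let $f:X\dashrightarrow X'$ be a K-equivalence of compact complex manifolds of dimension at most four. Then $f|_U$ extends to a piecewise isomorphism from $X$ to $X'$.
\end{thm}

\begin{cor}
K-equivalent smooth complex projective fourfolds have the same class in $K_0(\Var_\C)$. In particular, this holds for birational Calabi--Yau fourfolds.
\end{cor}

\begin{thm}\label{thm:fibers}
Let $f:X\dashrightarrow X'$ be a K-equivalence of smooth complex projective varieties of any dimension, commuting with morphisms to a projective variety $B$. Assume that every fiber of $Z\to B$ has dimension at most two, and that only finitely many have dimension two. Then $f|_U$ extends to a piecewise isomorphism over $B$.
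\end{thm}

\subsection{Cancellation in low dimensions}
Let $k$ be a field of characteristic zero.

\begin{lemma}\label{lem:cancel}
Let $V$ and $V'$ be stably birational irreducible $k$-varieties of the same dimension $d$. If $d\leq1$, or if $d=2$ and $k=\C$, then they are birational.
\end{lemma}
\begin{proof}
This is classical. A stable birational equivalence identifies the algebraic closures of $k$ in the two function fields. This settles $d=0$ and lets us assume that both varieties are geometrically irreducible.

Suppose that $V'$ is not uniruled. Then $V\times\lP^m\dashrightarrow V'$ is constant on the general $\lP^m$, so $k(V')\subset k(V)$. This extension is finite, and $k(V')$ is algebraically closed in $k(V'\times\lP^m)$. Hence $k(V')=k(V)$. The same argument applies if $V$ is not uniruled.

Suppose that both are uniruled. If $d=1$, they are birational to conics, each with a point over the function field of the other. Such conics are isomorphic by Witt's theorem. If $d=2$ and $k=\C$, they are birationally ruled over two curves. These curves are stably birational, hence birational.
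\end{proof}

We need the theorem of Larsen and Lunts \cite{LL03}, valid over any field of characteristic zero by \cite{Bit04}. It provides a homomorphism $\operatorname{sb}$ from $K_0(\Var_k)$ to the free abelian group on stable birational classes. This homomorphism kills all multiples of $\lL$ and sends an irreducible smooth projective variety to its class.

\begin{lemma}\label{lem:pw}
Let $V$ and $V'$ be $k$-varieties of dimension $d$, where $d\leq1$, or $d=2$ and $k=\C$. Assume that
\begin{enumerate}
\item their $d$-dimensional components can be matched in stably birational pairs;
\item $P\cdot([V]-[V'])=0$ for a product $P$ of classes $\langle a\rangle$.
\end{enumerate}
Then $V$ and $V'$ are piecewise isomorphic.
\end{lemma}
\begin{proof}
By (1) and Lemma~\ref{lem:cancel}, we can remove isomorphic open subsets from $V$ and $V'$ so that the complements $R$ and $R'$ have dimension less than $d$. Then $P\cdot([R]-[R'])=0$. Since $P\equiv1$ modulo $\lL$, we get
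\begin{equation}\label{eq:sb}
	\operatorname{sb}([R])=\operatorname{sb}([R']).
\end{equation}
If $d\leq1$, then $R$ and $R'$ are finite. By (\ref{eq:sb}) they have the same residue fields with the same multiplicities, so $R\simeq R'$.

Let $d=2$ and $k=\C$. Up to an integer, $[R]$ is the sum of the classes of the smooth projective models of its one-dimensional components, and likewise for $[R']$. By (\ref{eq:sb}) and Lemma~\ref{lem:cancel}, each curve of positive genus occurs equally often in the two sums. Therefore
\[
	[R]-[R']=u\lL+v,\qquad u,v\in\Z,
\]
where $u$ is the difference between the numbers of rational components. The virtual Poincar\'e polynomial embeds $\Z[\lL]$ in $\Z[t]$, so $P\cdot(u\lL+v)=0$ forces $u=v=0$. Thus all one-dimensional components are birational in pairs and $[R]=[R']$. Removing isomorphic open curves leaves two finite sets with equal classes, hence of equal cardinality.
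\end{proof}

\subsection{Proofs of Theorems~\ref{thm:four} and \ref{thm:fibers}}
In both cases it suffices to find a piecewise isomorphism from $Z$ to $Z'$. By (\ref{eq:preimage}), one of them is empty only if the other is.

Suppose that $\dim X\leq4$. By Lemma~\ref{lem:rational}, $Z$ and $Z'$ are Moishezon of dimension at most two. Choose algebraic varieties piecewise isomorphic to them. Proposition~\ref{prop:match}, with $B$ a point, shows that these have the same dimension and satisfy hypothesis (1) of Lemma~\ref{lem:pw}. Proposition~\ref{prop:torsion} gives hypothesis (2). This proves Theorem~\ref{thm:four}.

For Theorem~\ref{thm:fibers}, let $b$ be the generic point of an irreducible closed subset $B_0\subset B$. Consider the reduced fibers $Z_b$ and $Z'_b$ over $k=\C(B_0)$. By assumption, either $\dim Z_b\leq1$, or $\dim Z_b=2$ and $k=\C$. The largest components of these fibers are the generic fibers of the members of $\mathcal{S}$ and $\mathcal{S}'$. So Proposition~\ref{prop:match} shows that the two fibers are both empty, or have the same dimension and satisfy (1). Restricting the relation of Proposition~\ref{prop:torsion} to $b$ gives (2). Hence $Z_b$ and $Z'_b$ are piecewise isomorphic over $k$. This piecewise isomorphism spreads out over a dense open subset of $B_0$, and noetherian induction on $B$ finishes the proof. \qed

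\section{K\"ahler examples in higher dimensions}\label{sect:example}
Our goal here is to show that Theorem~\ref{thm:four} is optimal.

\begin{thm}\label{thm:example}
For every $n\geq5$ there are bimeromorphic compact K\"ahler manifolds $X$ and $X'$ of dimension $n$, with trivial canonical bundles, that are not piecewise isomorphic.
\end{thm}

We start from a flop of Calabi--Yau threefolds that changes the fixed locus of an automorphism. We then twist it over a complex torus, chosen so that the fixed locus can be recovered from the analytic subsets of the total space. The next lemma provides the obstruction.

\begin{lemma}\label{lem:count}
A piecewise isomorphism between compact complex spaces $V$ and $V'$ induces a bijection between their irreducible closed analytic subsets. Corresponding subsets are bimeromorphic.
\end{lemma}
\begin{proof}
Let $\Phi\subset V\times V'$ be the graph, and let $A\subset V$ be irreducible and closed. The constructible set $\Phi\cap(A\times V')$ contains a dense Zariski open subset of each component of its closure, and it maps bijectively to $A$. So exactly one component $\Phi_A$ of the closure dominates $A$. Let $A'$ be its image in $V'$. Both projections are injective on a dense Zariski open subset of $\Phi_A$, so $\Phi_A$ is bimeromorphic to $A$ and to $A'$. The same construction for the inverse bijection, applied to $A'$, returns $\Phi_A$ and hence $A$.
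\end{proof}

\subsection{Two resolutions of a Kummer threefold}
Let $\omega$ be a primitive cube root of unity and $E=\C/\Z[\omega]$. Let $H\simeq(\Z/2\Z)^2$ act on $E^3$ by changing an even number of signs, and consider the well-known quotient $\overline{Y}=E^3/H$. The group $G=\langle\omega\rangle$ acts on $E^3$ by scalars, and hence on $\overline{Y}$. Both groups preserve $dz_1\wedge dz_2\wedge dz_3$.

Let $\Sigma\subset\overline{Y}$ be the singular locus, and let $\Sigma_1\subset\Sigma$ be the image of $E\times E[2]\times E[2]$. Away from the images of the $64$ points of $E[2]^3$, the singularities are transversally of type $A_1$. At these $64$ \emph{special points} the local model is
\[
	\C^3/H=\{t^2=x_1x_2x_3\},\qquad x_i=z_i^2,\quad t=z_1z_2z_3.
\]
This is the toric variety of the cone over the triangle $e_1e_2e_3$, with respect to the lattice generated by the $e_i$ and the midpoints $e_{ij}=\frac12(e_i+e_j)$. We write $(s_1,s_2,s_3)$ for barycentric coordinates on the triangle.

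Let $Y$ be the normalized blowup of $\overline{Y}$ along $\Sigma$. The local ideal of $\Sigma$ is $(t,x_1x_2,x_1x_3,x_2x_3)$. So $Y$ is given by the domains of linearity of
\[
	\min(1,\;2-2s_1,\;2-2s_2,\;2-2s_3),
\]
and the interior edges of this subdivision are
\begin{equation}\label{eq:edges}
	e_{12}e_{13},\quad e_{12}e_{23},\quad e_{13}e_{23}.
\end{equation}

Let $Y'$ be obtained from the normalized blowup along $\Sigma_1$ by blowing up its singular locus. The local ideal of $\Sigma_1$ is $(t,x_2,x_3)$, so the first step cuts the triangle along $s_2=s_3$. Each half is the product of a line and an $A_1$ singularity, and the second step inserts $e_{12}$ and $e_{13}$. The interior edges are now
\begin{equation}\label{eq:edges'}
	e_1e_{23},\quad e_{12}e_{23},\quad e_{13}e_{23}.
\end{equation}

Both subdivisions consist of four unimodular triangles. Thus $Y$ and $Y'$ are projective crepant resolutions of $\overline{Y}$, and they agree away from the special points. The group $G$ acts on both, preserving a nowhere vanishing holomorphic $3$-form.

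\begin{lemma}\label{lem:fixed}
Only finitely many irreducible curves on $Y$ and $Y'$ are fixed pointwise by $G$, and all of them are rational. If $Y$ has $e$ such curves, then $Y'$ has $e+1$.
\end{lemma}
\begin{proof}
For each $h\in H$, the endomorphism $\omega h-1$ of $E^3$ is an isogeny. So $G$ has finitely many fixed points on $\overline{Y}$. The fibers of the two resolutions are points or finite unions of rational curves, which proves the first assertion.

Since $\omega-1$ is invertible on $E[2]$, the origin is the only special point fixed by $G$. It remains to compare the fibers over the origin. Their components correspond to the edges (\ref{eq:edges}) and (\ref{eq:edges'}). The curve of the edge $e_{ij}e_{ik}$ has coordinate $z_jz_k/z_i$, which $\omega$ multiplies by $\omega$. The curve of the edge $e_1e_{23}$ has coordinate $z_2^2/z_3^2$, which is invariant. Hence the fiber in $Y$ contains no pointwise fixed curve, and the fiber in $Y'$ contains exactly one.
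\end{proof}

\subsection{Twisting over a torus}
Let $T$ be a very general complex torus of dimension $n-3\geq2$. We use three standard properties of $T$: it has no nonconstant meromorphic functions, its proper closed analytic subsets are finite, and $\operatorname{End}(T)=\Z$. Let $G$ act on $T$ through translation by a point of order three, and put $S=T/G$. The torus $S$ inherits the first two properties. We define
\[
	X=(Y\times T)/G,\qquad X'=(Y'\times T)/G.
\]
The diagonal actions are free, and they preserve a K\"ahler form and a holomorphic volume form. So $X$ and $X'$ are compact K\"ahler $n$-folds with trivial canonical bundles. They are bimeromorphic, since both resolve $(\overline{Y}\times T)/G$.

\begin{lemma}\label{lem:dichotomy}
Let $Q$ be a projective variety and $V\subset Q\times T$ an irreducible closed analytic subset. Then $V$ is Moishezon, or $V=V_0\times T$ for a subvariety $V_0\subset Q$. The same holds with $S$ in place of $T$.
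\end{lemma}
\begin{proof}
Let $V_0$ be the image of $V$ in $Q$. Each fiber of $V\to V_0$ is finite or equal to $T$. If some fiber is finite, the map is generically finite and $V$ is Moishezon. Otherwise $V=V_0\times T$.
\end{proof}

\begin{prop}\label{prop:subsets}
The irreducible closed analytic subsets of $X$ that are bimeromorphic to $\lP^1\times S$ are exactly the subsets $C\times S$, where $C\subset Y$ is an irreducible curve fixed pointwise by $G$. The same holds for $X'$ and $Y'$.
\end{prop}
\begin{proof}
If $C$ is fixed pointwise, then $(C\times T)/G=C\times S$, and $C$ is rational by Lemma~\ref{lem:fixed}.

Conversely, let $V\subset X$ be bimeromorphic to $\lP^1\times S$. Let $\widetilde{V}$ be a component of its preimage in $Y\times T$. As $V$ is not Moishezon, neither is $\widetilde{V}$. By Lemma~\ref{lem:dichotomy} and a dimension count, $\widetilde{V}=C\times T$ for an irreducible curve $C$.

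Suppose that $C$ is not fixed pointwise. A general $y\in C$ then has trivial stabilizer, so $\{y\}\times T$ embeds in $V$. These tori sweep out a dense subset of $V$. A general one is therefore bimeromorphic to a closed analytic subset of $\lP^1\times S$. That subset is not Moishezon, so by Lemma~\ref{lem:dichotomy} it has the form $\{p\}\times S$. Bimeromorphic tori are isomorphic, whence $S\simeq T$. The quotient map $T\to S$ then gives an endomorphism of $T$ of degree three. This is impossible, because multiplication by $m$ has degree $m^{2(n-3)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
Count the irreducible closed analytic subsets bimeromorphic to $\lP^1\times S$. By Proposition~\ref{prop:subsets} and Lemma~\ref{lem:fixed}, there are $e$ of them in $X$ and $e+1$ in $X'$. Lemma~\ref{lem:count} rules out any piecewise isomorphism. \qed

\medskip
\noindent{\bf Remark.} If we take $T$ to be an abelian variety instead, then $X$ and $X'$ are projective. Their maps to $B=(\overline{Y}\times T)/G$ have fibers of dimension at most one, so they are piecewise isomorphic by Theorem~\ref{thm:fibers}. Thus the answer to Question~\ref{ques:main} can change when a flop is deformed, and this construction cannot yield a projective counterexample.

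\section{K-equivalences over $p$-adic fields}\label{sect:padic}
Let $F$ be a finite extension of $\Q_p$ with residue field $\F_q$. Serre \cite{Ser65} showed that a nonempty compact $F$-analytic manifold of pure positive dimension is a finite disjoint union of balls. It is determined by its dimension and the number of balls modulo $q-1$. This invariant extends to a motivic measure sending $\lL$ to $1$, so it is a candidate obstruction that the completed Grothendieck ring does not control. We show that it gives no obstruction.

\begin{thm}\label{thm:padic}
If $X$ and $X'$ are K-equivalent smooth projective varieties over $F$, then $X(F)$ and $X'(F)$ are isomorphic $F$-analytic manifolds.
\end{thm}
\begin{proof}
We may assume that $\dim X>0$. By the Lang--Nishimura lemma, we may also assume that both sets are nonempty.

The factors $\langle a\rangle$ of Proposition~\ref{prop:torsion} need not be invertible modulo $q-1$, so we first lift Serre's invariant to a torsion-free ring. Let $\Lambda=\overline{\Z}[1/p]$, where $\overline{\Z}$ is the ring of algebraic integers. Let $R$ be the monoid ring over $\Z$ of $(\Lambda\setminus\{0\})/q^{\Z}$. For a variety $V$ over $\F_q$, rationality of the zeta function gives a unique expression
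\[
	\#V(\F_{q^m})=\sum_in_i\alpha_i^m\qquad(m\geq1),
\]
with nonzero integers $n_i$ and distinct nonzero algebraic integers $\alpha_i$. The rule $V\mapsto\sum_in_i[\alpha_i]$ defines a ring homomorphism $K_0(\Var_{\F_q})\to R$. It kills $\lL-1$ and is invariant under universal homeomorphisms.

Nicaise \cite{Nic11} constructs a ring homomorphism from $K_0(\Var_F)$ to the quotient of $K_0(\Var_{\F_q})$ by $\lL-1$ and by universal homeomorphisms. It sends a smooth projective variety to the special fiber of a weak N\'eron model. By composition we obtain a ring homomorphism
\[
	\sigma:K_0(\Var_F)\to R,\qquad\sigma(\langle a\rangle)=a.
\]
By Proposition~\ref{prop:torsion}, a positive integer annihilates $\sigma([X])-\sigma([X'])$. Since $R$ is torsion-free, $\sigma([X])=\sigma([X'])$.

Let $N$ and $N'$ count the $\F_q$-points on weak N\'eron models of $X$ and $X'$. By Hensel's lemma, $X(F)$ and $X'(F)$ are disjoint unions of $N$ and $N'$ balls. The homomorphism $R\to\Lambda/(q-1)$ given by $[\alpha]\mapsto\alpha$ sends $\sigma([X])$ to $N$ and $\sigma([X'])$ to $N'$. As $(q-1)\Lambda\cap\Z=(q-1)\Z$, we conclude that $N\equiv N'$ modulo $q-1$, and Serre's theorem applies.
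\end{proof}

\end{document}
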